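\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eqdef}{\overset{\rm def}{=}}
\newcommand{\wto}{\rightharpoonup}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\begin{document}

\title[Whitham's theory for the Klein-Gordon equation]
{Validity of Whitham's modulation theory for the nonlinear Klein-Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

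\begin{abstract}
We justify Whitham's modulation theory for the equation $\e^2(\p_t^2-\Delta)u+W'(u)=0$, in any space dimension and for any smooth periodic potential $W$. For kink trains the approximation holds as long as the solution of Whitham's equation stays smooth and subluminal, and it is stable, uniformly in $\e$, under finite energy perturbations of any size. The difficulty is that space is filled with moving layers of amplitude one and width $\e$. We also justify the theory for periodic waves of the other types when the potential and the modulation are analytic, and we show that these waves are not stable under smooth perturbations, except possibly in a finite-gap case. For the sine-Gordon equation there is no exception.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the limit $\e\to0$ of the nonlinear Klein-Gordon equation
\begin{equation}\label{KG}
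\e^2(\p_t^2u^\e-\Delta u^\e)+W'(u^\e)=0,\qquad (t,x)\in S_T\eqdef[0,T]\times\R^d,
\end{equation}
where $d\ge1$, $u^\e$ is real-valued, and $W\in C^\infty(\R)$ is $2\pi$-periodic. The choice $W=1-\cos u$ gives the sine-Gordon equation. Since $W'$ is Lipschitz, any data in $H^1_{\rm loc}\times L^2_{\rm loc}$ generate a unique solution in $C([0,T];H^1_{\rm loc})\cap C^1([0,T];L^2_{\rm loc})$, and the speed of propagation is at most one. We call these the finite energy solutions.

Let $\theta(t,x)$ be affine, with $\sigma\eqdef|\nabla\theta|^2-(\p_t\theta)^2\ne0$. Then $U(\theta/\e)$ solves \eqref{KG} if and only if
\begin{equation}\label{profile}
\sigma U''=W'(U).
\end{equation}
A nonconstant solution $U(Z)$ of \eqref{profile} is called a \emph{periodic wave} if it is librational, $U(Z+2\pi)=U(Z)$, or rotational, $U(Z+2\pi)=U(Z)+2\pi$. It is subluminal if $\sigma>0$ and superluminal if $\sigma<0$. The subluminal rotational waves are the \emph{kink trains}, which describe for instance arrays of fluxons in long Josephson junctions. A \emph{branch} is a smooth family $U(\sigma,Z)$ of periodic waves, with $\sigma$ in an open interval $\Lambda\not\ni0$.

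Whitham \cite{W65,W74} predicted that there are solutions of the form
\begin{equation}\label{ansatz}
u^\e(t,x)\approx U\Bigl(\sigma(t,x),\frac{\theta(t,x)}\e\Bigr),\qquad \sigma=|\nabla\theta|^2-(\p_t\theta)^2,
\end{equation}
where the phase is no longer affine but solves the averaged equation
\begin{equation}\label{Wh}
\p_t\bigl(a(\sigma)\p_t\theta\bigr)-\operatorname{div}\bigl(a(\sigma)\nabla\theta\bigr)=0,
\qquad a(\sigma)\eqdef\frac1{2\pi}\int_0^{2\pi}(\p_ZU)^2\,dZ.
\end{equation}
The Klein-Gordon equation is the basic example of his theory \cite[Chapter 14]{W74}, and the formal WKB expansion goes back to Luke \cite{Luke}. The validity problem asks whether \eqref{ansatz}-\eqref{Wh} describe true solutions on a time interval independent of $\e$.

For integrable equations in one space dimension this problem can be attacked by inverse scattering. We refer to \cite{LL,DVZ} for the KdV equation, to \cite{JLM} for the cubic Schr\"odinger equation, and to Buckingham and Miller \cite{BM} for special multi-soliton solutions of the sine-Gordon equation. Without integrability, the results that we know for conservative equations concern waves generated by a gauge symmetry, so that the fast phase can be factored out. This is the case of the plane waves of nonlinear Schr\"odinger equations: see \cite{Ge,DS} for analytic data and \cite{Gr,CR,BKZ} for Sobolev data. Model problems that keep some features of the general case were solved in \cite{DSS,BDS}. For general periodic waves of Hamiltonian equations, the modulation system has been related to the spectrum of a uniform wave \cite{BNR,JMMP}, while the nonlinear theories of \cite{DSSS,JNRZ} rely on dissipation. The motion of a single layer in semilinear wave equations was obtained in \cite{Je,PJM}. To the best of our knowledge, the validity problem for \eqref{KG} has remained open outside the integrable case.

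The obstacle is stability. The linearization of \eqref{KG} at \eqref{ansatz} contains the potential $\e^{-2}W''(U)$, which changes sign and varies on the scale $\e$ in space and time. A direct energy estimate therefore loses a factor $e^{Ct/\e}$. Gui and Zhang \cite{GZ} met an obstacle of the same kind for the Gross-Pitaevskii equation with a Dirichlet condition, where the WKB amplitude $a^\e$ has a boundary layer of order one. They wrote the limit system as a wave equation for the phase. They then tested the error equation with the time derivative, which is tangent to the layer, and absorbed the singular potential $\e^2\Delta a^\e/a^\e$ by Hardy's inequality under a smallness assumption.

We carry this idea over to kink trains, which consist of $O(1/\e)$ curved and moving layers per unit length. The time derivative is replaced by a vector field tangent to all the layers, and this field is timelike precisely because $\sigma>0$. The singular potential has the form $W''(U)\approx\e^2\Box\beta/\beta$ with $\beta\approx\p_ZU>0$, so Hardy's inequality can be used in its sharp form, the ground state substitution. No smallness is then needed. Moreover the substitution has an exact nonlinear version, because the phase shifts of the approximate solution foliate $S_T\times\R$. Such foliations are the classical fields of extremals of the calculus of variations (see \cite{Mo} for periodic integrands). For a uniform wave our energy reduces to Bogomolny's completion of the square, and related functionals were used for one interface in \cite{Je,FLS}.

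In this way we solve the validity problem for all smooth modulations of kink trains (Theorem \ref{thm1}). We complete the picture by treating analytic modulations of any branch (Theorem \ref{thm2}), and by showing that the restriction to kink trains in the smooth case is essentially necessary (Theorem \ref{thm3}).

We close this section with our notation. Greek indices run from $0$ to $d$, Latin indices from $1$ to $d$, and repeated indices are summed. We set $\p=(\p_\mu)=(\p_t,\nabla)$ and raise indices with $\eta={\rm diag}(-1,1,\dots,1)$. Thus $k\cdot l=k^\mu l_\mu$ for space-time vectors and $\Box=\Delta-\p_t^2$, while $|\cdot|$ is always the Euclidean norm. On profiles, a prime denotes $\p_Z$ and $\av{\cdot}$ is the mean over $Z\in\T=\R/2\pi\mathbb Z$. The space $C_b^\infty$ consists of the functions that are bounded with all their derivatives. The norm of $H^N_{\rm ul}$ is the supremum of the $H^N$ norms over unit balls. Finally, $O(\e^\infty)$ means $O(\e^n)$ for every $n$, and the constants $c,C>0$ never depend on $\e$.

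\section{Formal asymptotic analysis}\label{sec2}

In this section $U(\sigma,Z)$ is any branch.

\subsection{The linearized profile equation}
Replacing $U(\sigma,Z)$ by $U(\sigma,Z+\alpha(\sigma))$ with $d\alpha/d\sigma=-\av{U'U_\sigma}/a$, we may and always shall assume that
\begin{equation}\label{norm}
\av{U'U_\sigma}=0.
\end{equation}
Differentiating \eqref{profile} gives
\begin{equation}\label{L}
LU'=0,\qquad LU_\sigma=U'',\qquad\text{where}\quad L\eqdef-\sigma\p_Z^2+W''(U).
\end{equation}
Hence $ZU'+2\sigma U_\sigma$ is a second solution of $LV=0$. It is not periodic, so the kernel of $L$ on $\T$ is spanned by $U'$. By the Fredholm alternative, for every $N$ the map
\begin{equation}\label{iso}
(V,\lambda)\longmapsto\bigl(LV-\lambda U',\av{U'V}\bigr)
\end{equation}
is an isomorphism from $C^{N+2}(\T)\times\R$ onto $C^N(\T)\times\R$, and it depends smoothly on $\sigma$. In particular $LV=f$ has a periodic solution if and only if $\av{U'f}=0$.

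\subsection{Two-scale expansion}
Given a phase $\theta^\e(t,x)$ and a corrector $V^\e(t,x,Z)$ which is periodic in $Z$, we set
\begin{equation}\label{two}
k^\e=\p\theta^\e,\quad\sigma^\e=k^\e\cdot k^\e,\quad\cU=U(\sigma^\e,Z)+V^\e,\quad u^a=\cU\Bigl(t,x,\frac{\theta^\e}\e\Bigr).
\end{equation}
Then $-\e^2\Box u^a+W'(u^a)=\cR(t,x,\theta^\e/\e)$, where, by \eqref{profile},
\begin{equation}\label{R}
\begin{split}
\cR\eqdef{}&-\sigma^\e(V^\e)''+W'\bigl(U(\sigma^\e)+V^\e\bigr)-W'\bigl(U(\sigma^\e)\bigr)\\
&-\e\bigl(2k^\e\cdot\p\,\cU'+(\Box\theta^\e)\,\cU'\bigr)-\e^2\Box\,\cU.
\end{split}
\end{equation}
The first line equals $-\sigma^\e\cU''+W'(\cU)$, whose product with $\cU'$ has mean zero. Since also $\av{\p\,\cU'\cdot\p\,\cU}=0$, we obtain
\begin{equation}\label{J}
\av{\cU'\cR}=-\e\,\p_\mu J^\mu,\qquad J\eqdef\av{(\cU')^2}\,k^\e+\e\av{\cU'\p\,\cU}.
\end{equation}

Let us take $\theta^\e=\theta$ and $V^\e=\e V_1$, and write $k=\p\theta$. Unless another argument is displayed, $U$, $L$ and $a$ are evaluated at $\sigma=k\cdot k$. The term of order $\e$ in $\cR$ vanishes if
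\begin{equation}\label{V1}
LV_1=f_1\eqdef2(k\cdot\p\sigma)U_\sigma'+(\Box\theta)U'.
\end{equation}
The solvability condition is $\av{U'f_1}=\p_\mu(ak^\mu)=0$, which is \eqref{Wh}. Moreover \eqref{norm} and \eqref{L} yield
\begin{equation}\label{cancel}
\av{U_\sigma f_1}=0,\qquad\text{and so}\qquad\av{U'V_1'}=-\av{U''V_1}=-\av{U_\sigma LV_1}=0.
\end{equation}
Thus $J=ak+O(\e^2)$, and the phase needs no correction of order $\e$ (compare the formal analysis in \cite{BH}). The later corrections are governed by the linearization of \eqref{Wh}, namely the operator $\p_\mu(g^{\mu\nu}\p_\nu\,\cdot)$ with
\begin{equation}\label{g}
g^{\mu\nu}(k)\eqdef\frac{\p(ak^\mu)}{\p k_\nu}=a\eta^{\mu\nu}+2a_\sigma k^\mu k^\nu.
\end{equation}

\section{The main results and an outline of the proof}\label{sec3}

We start with the limit equation for kink trains. Its hyperbolicity is classical (see \cite{JMMP}). In Section \ref{sec4} we prove it in the following form.

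\begin{prop}\label{prop1}
For each $\sigma>0$ there is a unique $E(\sigma)>-\min W$ such that
\begin{equation}\label{P}
P(\sigma,u)\eqdef\Bigl(\frac{2(E(\sigma)+W(u))}\sigma\Bigr)^{\frac12}\quad\text{satisfies}\quad\int_0^{2\pi}\frac{du}{P(\sigma,u)}=2\pi.
\end{equation}
Up to translations, the kink trains form one branch over $(0,\infty)$, on which $U'=P(\sigma,U)>0$ and
\begin{equation}\label{b}
b\eqdef a+2\sigma a_\sigma=\av{(U')^{-2}}^{-1}\in(0,a].
\end{equation}
For this branch, let $\nabla\theta_0^{\rm in},\theta_1^{\rm in}\in C_b^\infty(\R^d)$ satisfy $\inf\bigl(|\nabla\theta_0^{\rm in}|^2-(\theta_1^{\rm in})^2\bigr)>0$. Then there are $T>0$ and a unique $\theta$ with Cauchy data $(\theta_0^{\rm in},\theta_1^{\rm in})$ such that
\begin{equation}\tag{$\cA$}
\theta\text{ solves \eqref{Wh} on }S_T,\qquad\p\theta\in C_b^\infty(S_T),\qquad\inf_{S_T}\sigma>0.
\end{equation}
\end{prop}

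From now on $(\cA)$ refers to the branch of kink trains, and $T$ is any time for which it holds. The approximate solution is built in Section \ref{sec5}.

\begin{prop}\label{prop2}
Assume $(\cA)$. For small $\e$ there are $\theta^\e$ and $V^\e$ with asymptotic expansions in $C_b^\infty$
\[
\theta^\e-\theta\sim\sum_{n\ge2}\e^n\theta_n,\qquad V^\e\sim\sum_{n\ge1}\e^nV_n,
\]
such that $V_1$ solves \eqref{V1} and $\cR=O(\e^\infty)$ in $C_b^\infty(S_T\times\T)$.
\end{prop}

For small $\e$ we then have $c\le\cU'\le C$. Consequently \emph{every} real function $u$ on $S_T$ can be written in exactly one way as
\begin{equation}\label{phi}
u(t,x)=\cU\Bigl(t,x,\frac{\theta^\e(t,x)+\phi(t,x)}\e\Bigr).
\end{equation}
We estimate $\phi$ instead of $u-u^a$. Fix any $x_0\in\R^d$ and let
\[
K_t\eqdef\{x:\ |x-x_0|<1+T-t\}.
\]
The next proposition, proved in Section \ref{sec7}, is the heart of the paper.

\begin{prop}\label{prop3}
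Assume $(\cA)$. There are $C,\e_0>0$, independent of $x_0$, such that for $\e\le\e_0$ and every finite energy solution $u$ of \eqref{KG},
\begin{equation}\label{stab}
\sup_{0\le t\le T}\|\p\phi(t)\|_{L^2(K_t)}\le C\bigl(\|\p\phi(0)\|_{L^2(K_0)}+\e^{-1}\|\cR\|_{L^\infty}\bigr).
\end{equation}
\end{prop}

We measure the distance from a solution to the modulated kink train by
\[
\cD^\e(t)\eqdef\|\e u^\e-\theta\|_{L^2(K_t)}+\bigl\|\e\p u^\e-P(\sigma,u^\e)\p\theta\bigr\|_{L^2(K_t)}.
\]
We can now state our main theorem.

\begin{thm}\label{thm1}
Let $d\ge1$, let $W$ be smooth and $2\pi$-periodic, and assume $(\cA)$. There are $C,\e_0>0$, independent of $x_0$, such that the following holds for $\e\le\e_0$.

\smallskip
\noindent{\rm(1)} Every finite energy solution of \eqref{KG} satisfies
\begin{equation}\label{main}
\sup_{0\le t\le T}\cD^\e(t)\le C\bigl(\cD^\e(0)+\e\bigr).
\end{equation}
Let $F(u,p)$ be smooth on $\T\times\R^{1+d}$, with $|\nabla_pF|\le C_F(1+|p|)$. If $\cD^\e(0)\to0$, then for each $t\in[0,T]$, in the sense of distributions on $K_t$,
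\begin{equation}\label{weak}
F(u^\e,\e\p u^\e)\longrightarrow\av{F(U,U'\p\theta)}.
\end{equation}

\noindent{\rm(2)} If $u^\e=U(\sigma,\theta/\e)$ and $\e\p_tu^\e=U'(\sigma,\theta/\e)\p_t\theta$ at $t=0$, then $\cD^\e(t)\le C\e$ and
\[
u^\e-U\Bigl(\sigma,\frac\theta\e\Bigr)\to0,\qquad\e\p u^\e-U'\Bigl(\sigma,\frac\theta\e\Bigr)\p\theta\to0\qquad\text{in }C([0,T];L^2_{\rm loc}).
\]

\noindent{\rm(3)} If the Cauchy data of $u^\e$ and $u^a$ differ by $O(\e^\infty)$ in $C_b^\infty(\R^d)$, then $u^\e-u^a=O(\e^\infty)$ in $C_b^\infty(S_T)$ as $\e\to0$. In particular $u^\e=U(\sigma,\theta/\e)+O(\e)$ uniformly on $S_T$.
\end{thm}

The convergence \eqref{weak} applies to the densities and fluxes of energy and momentum, so it also justifies Whitham's averaged conservation laws. Note that the data in part (2) contain no corrector.

The next result, proved in Section \ref{sec8}, covers waves of every type, whether \eqref{Wh} is hyperbolic or not.

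\begin{thm}\label{thm2}
Let $U$ be a real analytic branch over $\Lambda$, and let $W$ be real analytic near its range. Let $\theta$ be a real solution of \eqref{Wh} such that $\p\theta$ has a bounded holomorphic extension to $\{|t|+|{\rm Im}\,x|<R_0\}$ for some $R_0>0$. Assume that $\p\theta(0,x)$, $x\in\R^d$, stays in a compact subset of $\{k:\ k\cdot k\in\Lambda,\ g^{00}(k)\ne0\}$. Then there are $T_1>0$ and, for small $\e$, solutions $u^\e$ of \eqref{KG} such that
\[
\Bigl|u^\e-U\Bigl(\sigma,\frac\theta\e\Bigr)\Bigr|+\Bigl|\e\p u^\e-U'\Bigl(\sigma,\frac\theta\e\Bigr)\p\theta\Bigr|\le C\e\qquad\text{on }S_{T_1}.
\]
\end{thm}

Such phases are provided by the Cauchy-Kovalevskaya theorem. For librational waves only the values of $W$ near the range of the wave matter. After rescaling $u$, Theorem \ref{thm2} therefore also applies to nonperiodic potentials, such as polynomials.

Finally, in Section \ref{sec9} we turn the known linear instabilities of the other waves (see \cite{JMMP}) into counterexamples to the analogue of Theorem \ref{thm1}(3).

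\begin{thm}\label{thm3}
Let $U$ be a periodic wave with parameter $\sigma$, and let $\theta$ be linear, with $k=\p\theta$ and $k\cdot k=\sigma$. Assume that either
\begin{itemize}
\item[(i)] $\sigma>0$ and $U$ is librational, or
\item[(ii)] $\sigma<0$ and the spectrum of $-L$ on $L^2(\R)$ does not contain all of $(0,\infty)$.
\end{itemize}
Then for any $N\in\mathbb N$ and $t_0>0$ there are $c>0$ and, for small $\e$, solutions $u^\e$ of \eqref{KG} with the following properties. Their Cauchy data differ from those of $U(\theta/\e)$ by functions supported in a fixed ball and of size $O(e^{-c/\e})$ in $C^N$. At some points $(t_\e,x_\e)\to(t_0,0)$, the distance from $(u^\e,\e\p u^\e)$ to the curve $\Gamma=\{(U(Z),U'(Z)k):Z\in\R\}$ is at least $c$.
\end{thm}

\begin{rmk}\label{rmk}
We check in Section \ref{sec9} that (ii) holds for all superluminal rotational waves if $W$ is not constant, and for all superluminal waves of the sine-Gordon equation. For that equation, Theorem \ref{thm1}(3) thus holds for kink trains and for no other periodic wave. For a general $W$ we leave open the smooth theory of the superluminal librational waves that violate (ii). Their Hill operator $-L$ has at most two open gaps. We also make no claim beyond the time at which $(\cA)$ breaks down.
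\end{rmk}

\section{The local well-posedness of Whitham's equation}\label{sec4}

\begin{proof}[Proof of Proposition \ref{prop1}]
The function $E\mapsto\int_0^{2\pi}(2(E+W))^{-1/2}du$ has a negative derivative on $(-\min W,\infty)$ and tends to $0$ at infinity. It tends to $+\infty$ at $-\min W$, because $W-\min W$ vanishes at least quadratically at a minimum. So \eqref{P} defines a smooth function $E(\sigma)$, and the solutions of $U'=P(\sigma,U)$ are kink trains.

Conversely, a solution of \eqref{profile} is even about any zero of its derivative. A rotational wave therefore has $U'>0$. When $\sigma>0$, the first integral $\frac\sigma2(U')^2-W(U)$ and the value of the period then give $U'=P(\sigma,U)$.

To prove \eqref{b}, write $U_\sigma=U'z$ with $z$ periodic. Since $U'L(U'z)=-\sigma((U')^2z')'$, the relation $LU_\sigma=U''$ integrates to
\[
2\sigma(U')^2z'=\tilde b-(U')^2
\]
for a constant $\tilde b$. The condition $\av{z'}=0$ gives $\tilde b=\av{(U')^{-2}}^{-1}$. On the other hand
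\[
a_\sigma=2\av{U'(U'z)'}=\av{(U')^2z'}=\frac{\tilde b-a}{2\sigma}.
\]
Hence $b=\tilde b$, and $b\le a$ by the Cauchy-Schwarz inequality.

By \eqref{g}, the form $g$ equals $a\eta$ on the orthogonal complement of the spacelike covector $k$, and $b\eta$ on $\R k$. So it is Lorentzian, and
\[
g^{00}=-a-\frac{a-b}\sigma(k^0)^2<0.
\]
Equation \eqref{Wh}, which reads $g^{\mu\nu}(\p\theta)\p_\mu\p_\nu\theta=0$, is thus strictly hyperbolic with respect to $t$, uniformly for $\p\theta$ in compact subsets of $\{\sigma>0\}$. Local existence and uniqueness follow from the standard theory of quasilinear wave equations and the finite speed of propagation (see \cite[Chapter 6]{Ho}, and \cite{Ka} for uniformly local spaces).
\end{proof}

We shall also use the corresponding linear fact. Under $(\cA)$, the equation
\begin{equation}\label{lin}
\p_\mu(g^{\mu\nu}\p_\nu\zeta)=f\in C_b^\infty(S_T),
\end{equation}
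with zero Cauchy data at $t=0$ or at $t=T$, has a unique solution in $C_b^\infty(S_T)$, and the speed of propagation is finite.

\section{Solvability of the higher order equations}\label{sec5}

\begin{proof}[Proof of Proposition \ref{prop2}]
All remainders in this proof are taken in $C_b^\infty$. We construct the coefficients by induction, so that for $\theta^\e=\theta+\sum_{1\le j<n}\e^j\theta_j$ and $V^\e=\sum_{1\le j<n}\e^jV_j$,
\begin{equation}\label{Hn}
\cR=O(\e^n)\qquad\text{and}\qquad\p_\mu J^\mu=O(\e^n).
\end{equation}
For such finite sums $\cR$ and $J$ are smooth in $\e$. The case $n=1$ follows from \eqref{R} and \eqref{Wh}.

Assume \eqref{Hn} and write $\cR=\e^nr_n+O(\e^{n+1})$. By \eqref{J} we have $\av{U'r_n}=0$. Hence \eqref{iso} provides $V_n\in C_b^\infty$ with $LV_n=-r_n$. After adding $\e^nV_n$ to $V^\e$ we get
\[
\cR=O(\e^{n+1}),\qquad\p_\mu J^\mu=\e^nh_n+O(\e^{n+1})
\]
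for some $h_n\in C_b^\infty(S_T)$.

Next we add $\e^n\theta_n$ to $\theta^\e$, keeping $V^\e$ fixed. The first line of \eqref{R} carries a factor $V^\e=O(\e)$ and the second a factor $\e$, so $\cR$ changes by $O(\e^{n+1})$. For the same reason $J-a(\sigma^\e)k^\e$ changes by $O(\e^{n+1})$. Therefore $J^\mu$ changes by $\e^ng^{\mu\nu}\p_\nu\theta_n+O(\e^{n+1})$. Let $\theta_n$ solve \eqref{lin} with $f=-h_n$ and zero data at $t=0$. Then \eqref{Hn} holds at rank $n+1$.

By \eqref{cancel} we have $h_1=0$, and so $\theta_1=0$. Borel's lemma gives functions $\theta^\e$ and $V^\e$ with the expansions just constructed, and for them $\cR=O(\e^\infty)$.
\end{proof}

\section{Two lemmas on the phase variable}\label{sec6}

Throughout Sections \ref{sec6} and \ref{sec7} we assume $(\cA)$, and $\phi$ is defined by \eqref{phi}. For a profile $h(t,x,Z)$ we write
\[
[h]\eqdef h\Bigl(t,x,\frac{\theta^\e+\phi}\e\Bigr).
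\]
Derivatives in $(t,x)$ inside the bracket are taken at fixed $Z$. We also set
\[
\beta\eqdef[\cU'],\qquad q\eqdef\p\phi\cdot\p\phi,\qquad Q^\mu_\nu\eqdef\beta^2\Bigl(\p^\mu\phi\,\p_\nu\phi-\frac12\delta^\mu_\nu q\Bigr).
\]
Whatever $\phi$ is, we have $c\le\beta\le C$, and $[\p\,\cU']$ and $[\cU'']$ are bounded.

\begin{lem}\label{lem1}
Let $u\in C^2$ satisfy $-\e^2\Box u+W'(u)=f$, and let $r\eqdef\e^{-1}\beta([\cR]-f)$. Then
\begin{equation}\label{EL}
\p_\mu(\beta^2\p^\mu\phi)=\e^{-1}\beta[\cU'']q+r.
\end{equation}
Moreover, for any smooth vector field $X=X^\nu\p_\nu$,
\begin{equation}\label{mult}
\p_\mu(Q^\mu_\nu X^\nu)=Q^\mu_\nu\p_\mu X^\nu-\beta[X\cU']q-\e^{-1}(X\theta^\e)\beta[\cU'']q+rX\phi.
\end{equation}
\end{lem}

\begin{proof}
For $s\in\R$ let $v(t,x,s)=\cU(t,x,(\theta^\e+s)/\e)$ and $B=\e\p_sv$. For each fixed $s$,
\[
-\e^2\Box v+W'(v)=\cR\bigl(t,x,(\theta^\e+s)/\e\bigr).
\]
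Below, $B$ and its partial derivatives are evaluated at $s=\phi$, so that $B=\beta$. The chain rule applied to $u=v(t,x,\phi)$ gives
\[
B\Box\phi+2\p B\cdot\p\phi+(\p_sB)q=\e^{-1}([\cR]-f).
\]
Multiplying by $B$ and using $\p\beta=\p B+(\p_sB)\p\phi$, we find
\[
\p_\mu(\beta^2\p^\mu\phi)=B(\p_sB)q+r.
\]
This is \eqref{EL}, since $\p_sB=\e^{-1}[\cU'']$. It follows that
\[
\p_\mu Q^\mu_\nu=\bigl(B(\p_sB)q+r\bigr)\p_\nu\phi-\beta(\p_\nu\beta)q=r\p_\nu\phi-B(\p_\nu B)q.
\]
As $\p_\nu B=[\p_\nu\cU']+\e^{-1}(\p_\nu\theta^\e)[\cU'']$, we obtain \eqref{mult}.
\end{proof}

\begin{rmk}\label{rmkmol}
Let $u$ be a finite energy solution, with $\e$ fixed, and let $u_\delta=j_\delta*u$ be a mollification in $x$. Then $u_\delta$ is $C^2$, and Lemma \ref{lem1} applies with $f_\delta=W'(u_\delta)-j_\delta*W'(u)$, which tends to $0$ in $C([0,T];L^2_{\rm loc})$. The map $(t,x,u)\mapsto\phi$ is smooth with bounded first derivatives, so $(\phi_\delta,\p\phi_\delta)\to(\phi,\p\phi)$ in the same space. Hence \eqref{EL} and \eqref{mult} hold for $u$, with $f=0$, after integration against test functions. This includes the boundary terms at $t=0$.
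\end{rmk}

The second lemma is needed only for Theorem \ref{thm1}(2). It is a variant of the classical formula for the homogenization of a laminate, in which the arithmetic mean $a$ of $(U')^2$ acts along the layers and the harmonic mean $b$ acts across them.

\begin{lem}\label{lem2}
Let $u^\e$ be finite energy solutions such that $\psi^\e\eqdef\phi/\e$ converges weakly in $H^1_{\rm loc}(S_T)$ to $\psi$. Then $\beta^2\p^\mu\psi^\e\wto g^{\mu\nu}\p_\nu\psi$ weakly in $L^2_{\rm loc}(S_T)$.
\end{lem}

\begin{proof}
Let $Y=\sigma^{-1}k^\mu\p_\mu$ and $\cT_\mu=\p_\mu-k_\mu Y$, so that $Y\theta=1$ and $\cT_\mu\theta=0$. Let $h\in C_b^\infty(S_T\times\T)$ have mean zero in $Z$. We claim that
\begin{equation}\label{three}
[h]\wto0,\qquad[h]\cT_\mu\psi^\e\wto0,\qquad[h]\beta^2Y\psi^\e\wto0.
\end{equation}
These sequences are bounded in $L^2_{\rm loc}$, so it suffices to argue with distributions in the interior of $S_T$. Let $H'=h$ with $\av H=0$. Since $\p\theta^\e=k+O(\e^2)$,
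\[
\p[H]=[\p H]+[h]\bigl(\e^{-1}k+\p\psi^\e+O(\e)\bigr).
\]
Hence $[h]=\e Y[H]+O(\e)(1+|\p\psi^\e|)$, which proves the first limit. Next,
\[
[h]\cT_\mu\psi^\e=\cT_\mu[H]-[\cT_\mu H]+O(\e),
\]
and the first limit applies to $H$ and to $\cT_\mu H$. This proves the second one.

For the third, \eqref{EL} shows that $\p_\mu(\beta^2\p^\mu\psi^\e)=\beta[\cU'']\,\p\psi^\e\cdot\p\psi^\e+O(\e^\infty)$, which lies in $L^1_{\rm loc}$. As $[H]\in H^1_{\rm loc}\cap L^\infty$, the product rule gives
\[
\sigma[h]\beta^2Y\psi^\e=\e\,\p_\mu\bigl([H]\beta^2\p^\mu\psi^\e\bigr)+O(\e)(1+|\p\psi^\e|^2),
\]
and \eqref{three} is proved.

Now $\beta^{\pm2}=[(U')^{\pm2}]+O(\e)$. Taking $h=(U')^2-a$ in the second limit, we get $\beta^2\cT_\mu\psi^\e\wto a\cT_\mu\psi$. Taking $h=(U')^{-2}-b^{-1}$ in the third, we get $Y\psi^\e-b^{-1}\beta^2Y\psi^\e\wto0$. Therefore
\[
\beta^2\p_\mu\psi^\e\wto a\cT_\mu\psi+bk_\mu Y\psi=a\p_\mu\psi+\frac{b-a}\sigma k_\mu\,k\cdot\p\psi,
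\]
and we conclude by \eqref{g} and \eqref{b}.
\end{proof}

\section{Validity of the WKB expansion for kink trains}\label{sec7}

\begin{proof}[Proof of Proposition \ref{prop3}]
We first assume that $u$ is as in Lemma \ref{lem1}. We use \eqref{mult} with the time derivative along the layers,
\[
X=\p_t+X^j\p_j,\qquad X^j=-\frac{\p_t\theta^\e\,\p_j\theta^\e}{|\nabla\theta^\e|^2}.
\]
Its coefficients are bounded in $C_b^\infty$, and
\[
X\theta^\e=0,\qquad\sum_j(X^j)^2=1-\frac{\sigma^\e}{|\nabla\theta^\e|^2}\le1-c.
\]
The first property removes the singular term from \eqref{mult}. With $e=-Q^0_\nu X^\nu$ and $m^j=-Q^j_\nu X^\nu$ we thus have
\begin{equation}\label{local}
\p_te+\p_jm^j\le C|\p\phi|^2+Cr^2.
\end{equation}
The second property shows that
\[
e=\beta^2\Bigl(\frac12|\p\phi|^2+\p_t\phi\,X^j\p_j\phi\Bigr)\quad\text{satisfies}\quad c|\p\phi|^2\le e\le C|\p\phi|^2.
\]

Let $n$ be the outer unit normal to $K_t$, and let $\ell=\p_t-n_j\p_j$. Then
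\[
e+m^jn_j=\beta^2\Bigl((X\phi)(\ell\phi)-\frac12(X\cdot\ell)\,q\Bigr)\ge0.
\]
Indeed $X$ is timelike, $\ell$ is null, and both point to the future. In a Lorentz frame where $X$ is a multiple of $\p_t$, this is the Cauchy-Schwarz inequality. Integrating \eqref{local} over $K_t$ therefore gives
\[
\frac d{dt}\int_{K_t}e\,dx\le C\int_{K_t}e\,dx+C\e^{-2}\bigl(\|\cR\|_{L^\infty}^2+\|f\|_{L^2(K_t)}^2\bigr).
\]
We apply Gronwall's lemma with $u=u_\delta$ as in Remark \ref{rmkmol}, and let $\delta\to0$. This proves \eqref{stab}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We proceed in four steps.

\smallskip
\noindent{\bf Step 1.} The estimate \eqref{main}.

By \eqref{phi},
\[
\e u^\e=\theta^\e+\phi+\e[\cU-Z],\qquad\e\p u^\e=\beta(k^\e+\p\phi)+\e[\p\,\cU].
\]
The profile $\cU-Z$ is bounded, and $\cU'=P(\sigma,\cU)+O(\e)$. Hence, uniformly on $S_T$ and with respect to $u^\e$,
\begin{equation}\label{equiv}
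\e u^\e-\theta=\phi+O(\e),\qquad\e\p u^\e-P(\sigma,u^\e)k=\beta\,\p\phi+O(\e).
\end{equation}
We also have
\begin{equation}\label{L2}
\|\phi(t)\|_{L^2(K_t)}\le\|\phi(0)\|_{L^2(K_0)}+\int_0^t\|\p_t\phi(t')\|_{L^2(K_{t'})}\,dt'.
\end{equation}
Together with \eqref{stab}, this gives \eqref{main}.

\smallskip
\noindent{\bf Step 2.} The weak limits.

Let $\bar F(t,x)=\av{F(U,U'k)}$ and
\[
H(t,x,u)=\int_0^u\frac{F(v,P(\sigma,v)k)-\bar F}{P(\sigma,v)}\,dv.
\]
The change of variable $v=U(Z)$ shows that $H$ is $2\pi$-periodic in $u$, so that $H\in C_b^\infty$. With $\xi=\e\p u^\e-P(\sigma,u^\e)k$, the chain rule and the bound on $\nabla_pF$ give
\[
\e\frac{\nabla\theta}{|\nabla\theta|^2}\cdot\nabla\bigl(H(t,x,u^\e)\bigr)=F(u^\e,\e\p u^\e)-\bar F+O(\e+|\xi|+|\xi|^2).
\]
At each fixed time the left side tends to zero as a distribution, and $\xi\to0$ in $L^2(K_t)$ by \eqref{main}. This proves \eqref{weak}.

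\smallskip
\noindent{\bf Step 3.} Data without correctors.

For the data of part (2) we have $\cD^\e(0)\le C\e$, and hence $\cD^\e(t)\le C\e$. Let $\psi^\e=\phi/\e$. At $t=0$, with all profiles evaluated at $Z=\theta/\e$, the relation $[\cU]=U$ gives
\[
\psi^\e=-\e V_1/U'+O(\e^2),\qquad\beta=U'+\e\bigl(V_1'-U''V_1/U'\bigr)+O(\e^2).
\]
Inserting this in $\beta(\p_t\theta^\e+\e\p_t\psi^\e)+\e[\p_t\cU]=U'\p_t\theta$, we obtain
\[
\beta^2\p_t\psi^\e\big|_{t=0}=(U''V_1-U'V_1')\,\p_t\theta-U'U_\sigma\,\p_t\sigma+O(\e).
\]
The profile on the right has mean zero, by \eqref{norm} and \eqref{cancel}. Since $\nabla\theta$ does not vanish, it follows that
\begin{equation}\label{init}
\psi^\e|_{t=0}\to0\ \text{ uniformly},\qquad\beta^2\p_t\psi^\e|_{t=0}\wto0.
\end{equation}

By \eqref{equiv} and \eqref{L2}, $\psi^\e$ and $\p\psi^\e$ are bounded in $L^\infty([0,T];L^2_{\rm loc})$, because $x_0$ is arbitrary. Along a subsequence, $\psi^\e$ thus converges to some $\psi$ weakly in $H^1_{\rm loc}(S_T)$ and strongly in $C([0,T];L^2_{\rm loc})$, with $\psi(0)=0$.

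Add \eqref{EL} to \eqref{mult} written for the field $Y_\e=(\sigma^\e)^{-1}k^\e\cdot\p$. Since $Y_\e\theta^\e=1$, the singular terms cancel:
\[
\p_\mu\bigl(\beta^2\p^\mu\phi+Q^\mu_\nu Y_\e^\nu\bigr)=Q^\mu_\nu\p_\mu Y_\e^\nu-\beta[Y_\e\cU']q+r(1+Y_\e\phi).
\]
Here $Q$ and $q$ are $O(\e^2)$ in $L^1_{\rm loc}(\R^d)$, uniformly in $t\in[0,T]$. We divide by $\e$ and test with $\zeta\in C_c^\infty([0,T)\times\R^d)$. Lemma \ref{lem2} and \eqref{init} yield
\[
\int_{S_T}g^{\mu\nu}\p_\nu\psi\,\p_\mu\zeta\,dt\,dx=0.
\]
Given $f\in C_c^\infty((0,T)\times\R^d)$, we take for $\zeta$ the solution of \eqref{lin} with zero data at $t=T$. As $\psi(0)=0$, an integration by parts gives $\int\psi f=0$. Thus $\psi=0$, and the whole family $\psi^\e$ tends to zero in $C([0,T];L^2_{\rm loc})$.

Since $|u^\e-U(\sigma,\theta/\e)|\le C(|\psi^\e|+\e)$, the first limit in part (2) follows. The second follows from the first, from $\cD^\e\le C\e$ and from $U'=P(\sigma,U)$.

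\smallskip
\noindent{\bf Step 4.} The expansion to all orders.

Let $w=u^\e-u^a$. From \eqref{phi} and the formula for $\e\p u^\e$ in Step 1 we get
\[
c|\phi|\le\e|w|\le C|\phi|,\qquad|\p\phi|\le C(\e|\p w|+|w|).
\]
Under the assumption of part (3), \eqref{stab} and \eqref{L2} therefore give $\|w(t)\|_{L^2_{\rm ul}}=O(\e^\infty)$ on $[0,T]$. Moreover
\begin{equation}\label{w}
\e^2\Box w=W'(u^a+w)-W'(u^a)+\cR(t,x,\theta^\e/\e).
\end{equation}
By the local theory of semilinear wave equations, $w$ stays in $C_b^\infty$ as long as it stays bounded. Let $[0,T_\e]\subset[0,T]$ be the largest interval on which $\|w\|_{L^\infty}\le1$. On this interval Moser's inequality on unit balls gives
\[
\|W'(u^a+w)-W'(u^a)\|_{H^N_{\rm ul}}\le C_N\e^{-N}\|w\|_{H^N_{\rm ul}}.
\]
The local energy estimate for $\Box$ then yields
\[
\sup_{[0,T_\e]}\bigl(\|w\|_{H^{N+1}_{\rm ul}}+\|\p_tw\|_{H^N_{\rm ul}}\bigr)\le C_N\e^{-N-2}\sup_{[0,T_\e]}\|w\|_{H^N_{\rm ul}}+O(\e^\infty).
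\]
By induction on $N$, all these norms are $O(\e^\infty)$. Sobolev's embedding shows that $T_\e=T$ for small $\e$, and the higher time derivatives are estimated from \eqref{w}. The proof of Theorem \ref{thm1} is complete.
\end{proof}

\section{Analytic modulations of general periodic waves}\label{sec8}

As G\'erard \cite{Ge} did for the Schr\"odinger equation, we beat the growth $e^{Ct/\e}$ with an exponentially small residual. We obtain it by $O(1/\e)$ iterations on shrinking domains, in the manner of Neishtadt \cite{Ne}, using norms of Nagumo type (see \cite{Wa}).

For $M\ge1$ and $0<R\le1$, let
\[
d_R(t,x)=R-M|t|-|{\rm Im}\,x|,\qquad\Omega_R=\{(t,x)\in\C^{1+d}:\ d_R>0\}.
\]
For $h$ holomorphic on $\Omega_R$ with values in a Banach space, we set
\[
\|h\|_R=\sup_{\Omega_R}|h|+\sup_{\Omega_R}d_R^{1/2}|\nabla h|,\qquad Ih(t,x)=\int_0^th(t',x)\,dt'.
\]
The following lemma is proved in Appendix \ref{app}.

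\begin{lem}\label{lem3}
With constants independent of $M$ and $R$, and for $0<\delta<R$,
\begin{equation}\label{nag}
\|\p_\mu h\|_{R-\delta}\le M\delta^{-1}\|h\|_R,\qquad\|I\p_jh\|_R\le CM^{-1}\|h\|_R.
\end{equation}
Let $G(t,x,\xi)$ be holomorphic and bounded for $|t|+|{\rm Im}\,x|<2R_1$ and $\xi$ in a ball about the origin of a Banach space. If $R\le R_1$ and $\|\xi_1\|_R,\|\xi_2\|_R\le\varrho$ with $\varrho$ small, then
\begin{equation}\label{tay}
\bigl\|G(\xi_1)-G(\xi_2)-D_\xi G(0)(\xi_1-\xi_2)\bigr\|_R\le C\varrho\|\xi_1-\xi_2\|_R.
\end{equation}
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm2}]
{\bf Step 1.} An approximate fixed point.

Let $N=d+2$. Our unknown is a holomorphic function $z=(V,\lambda,p)$ of $(t,x)$, with values in $C^{N+2}(\T;\C)\times\C\times\C$. In \eqref{two} we take $V^\e=V$ and $\theta^\e=\theta+Ip$, so that $k^\e=k+(p,I\nabla p)$. We define
\[
\cF(z)=\Bigl(\cR-\lambda U',\ \av{U'V},\ J^0-ak^0+I\p_j(J^j-ak^j)\Bigr),
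\]
where $U$, $a$ and $k$ are those of $\theta$. Let $y$ be the list of the auxiliary variables
\[
I\nabla p,\qquad\e\p(V,p,I\nabla p),\qquad\e^2\p^2(V,p,I\nabla p).
\]
It depends linearly on $z$, and \eqref{nag} with $\delta=M^2\e$ gives
\begin{equation}\label{y}
\|y\|_{R-2M^2\e}\le CM^{-1}\|z\|_R.
\end{equation}

Choose $R_1\le1$ small. By \eqref{R} and \eqref{J}, both $\cR-\lambda U'\in C^N(\T;\C)$ and $J-ak$ are functions of $(t,x)$ and $\xi=(\e,z,y)$ of the kind considered in Lemma \ref{lem3}, and they vanish at $\xi=0$. The derivative of $(\cR-\lambda U',\av{U'V},J^0-ak^0)$ with respect to $z$ at $\xi=0$ is
\[
A(t,x)z=\bigl(LV-\lambda U',\ \av{U'V},\ g^{00}p+2k^0\av{U'V'}\bigr).
\]
By \eqref{iso} and the assumption on $g^{00}$, the operator $A$ is uniformly invertible for $t=0$ and real $x$. After decreasing $R_1$, the functions $A^{-1}$, $1/a$ and $1/g^{00}$ are holomorphic and bounded for $|t|+|{\rm Im}\,x|<2R_1$.

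Let $\Phi(z)=z-A^{-1}\cF(z)$. From \eqref{nag}, \eqref{tay} and \eqref{y} we get $\|\Phi(0)\|_{R_1}\le C\e$ and, for $R\le R_1$ and $\|z\|_R,\|\tilde z\|_R\le\varrho$,
\[
\|\Phi(z)-\Phi(\tilde z)\|_{R-2M^2\e}\le C(\e+\varrho+M^{-1})\|z-\tilde z\|_R,
\]
with $C$ independent of $M$. We fix $M$ large and $\varrho$ small, so that the factor on the right is at most $\frac12$ for small $\e$. By induction, the iterates $z_0=0$, $z_{n+1}=\Phi(z_n)$ satisfy
\[
\|z_{n+1}-z_n\|_{R_1-2nM^2\e}\le C2^{-n}\e.
\]
They are real for real $(t,x)$. We stop at the integer part $n$ of $R_1/(8M^2\e)$, and obtain $z=z_n$ with
\begin{equation}\label{approx}
\|z\|_{3R_1/4}\le C\e,\qquad\|\cF(z)\|_{3R_1/4}\le Ce^{-c/\e}.
\end{equation}

\noindent{\bf Step 2.} The residual and the phase.

The remainders in this step are measured by $\|\cdot\|_{R_1/2}$. We differentiate the third component of $\cF(z)$ in $t$ and use $\p_\mu(ak^\mu)=0$. This gives $\p_\mu J^\mu=O(e^{-c/\e})$. By \eqref{J} and the first component, $\lambda\av{\cU'U'}=O(e^{-c/\e})$. As $\av{\cU'U'}=a+O(\e)$, we conclude that $\lambda$ and $\cR$ are $O(e^{-c/\e})$.

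By \eqref{approx} and \eqref{nag}, $V$, $k^\e-k$ and their derivatives are $O(\e)$. So \eqref{R} reads $LV=\e f_1+O(\e^2)$, and as in \eqref{cancel} we get $\av{U'V'}=O(\e^2)$. Using also \eqref{norm}, we find
\[
J^\mu-ak^\mu=g^{\mu0}p+g^{\mu j}I\p_jp+O(\e^2).
\]
The third component of $\cF(z)$ now gives
\[
g^{00}p+g^{0j}I\p_jp+I\p_i\bigl(g^{i0}p+g^{ij}I\p_jp\bigr)=O(\e^2).
\]
If $M$ was chosen large enough, the terms containing $I$ are absorbed thanks to \eqref{nag}. Hence $p=O(\e^2)$, so that $\theta^\e-\theta$ and $k^\e-k$ are $O(\e^2)$. It follows that $u^a$ satisfies the estimate of the theorem on $S_{T_1}$ for $T_1\le R_1/(4M)$.

\smallskip
\noindent{\bf Step 3.} The exact solution.

Let $u^\e=u^a+w$, where $w$ solves \eqref{w} with zero data. We work in the variables $(\tau,x')=(t,x)/\e$. There the derivatives of $u^a$ of orders $1$ to $N$ are bounded, and by Cauchy's estimates the residual is $O(e^{-c/\e})$ in $C^N$. As long as $|w|\le1$, Moser's inequality and the energy estimate on successive time intervals of length one give
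\[
\|w(\tau)\|_{H^N_{\rm ul}}+\|\p_\tau w(\tau)\|_{H^{N-1}_{\rm ul}}\le Ce^{C_1\tau-c/\e}.
\]
Take $T_1\le c/(2C_1)$. Since $N-1>d/2$, a continuity argument shows that $|w|+\e|\p w|\le Ce^{-c/(2\e)}$ on $S_{T_1}$. Theorem \ref{thm2} follows.
\end{proof}

\section{Instability of the other periodic waves}\label{sec9}

We use the strong unstable manifold theorem in the following form (see \cite[Section 5]{HPS}). Let $\Psi$ be a smooth local diffeomorphism of a Banach space, with $\Psi(0)=0$. Suppose that the spectrum of $D\Psi(0)$ avoids a circle $|\lambda|=\kappa>1$ and has points outside it. Then $\Psi$ has a nonzero backward orbit which converges exponentially to $0$.

\begin{proof}[Proof of Theorem \ref{thm3}]
We first take $\e=1$. There are Lorentz coordinates $(t',x')$, with $t'=\gamma(t-\mathbf v\cdot x)$, $\gamma>0$ and $|\mathbf v|<1$, in which $\theta=\sqrt\sigma\,x_1'$ in case (i) and $\theta=\pm\sqrt{|\sigma|}\,t'$ in case (ii). We look for a solution $v=U(\theta)+w(t',x_1')$ with $w$ periodic in $x_1'$.

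In case (i), $U'$ changes sign, so $0$ is not the lowest eigenvalue of $L$ on $\T$. There are thus $\lambda>0$ and a periodic $z\ne0$ with $Lz=-\lambda^2z$, and $e^{\lambda t'}z(\theta)$ solves the linearized equation. In case (ii), choose $\xi^2>0$ outside the spectrum of $-L$. The equation $-Lz=\xi^2z$ has real Floquet multipliers off the unit circle. It gives a solution $z(\theta)\cos(\xi x_1')$ of the linearized equation which grows exponentially in $t'$.

In both cases we work on the circle whose length is the period of this mode in $x_1'$. Let $\Psi$ be the flow of the equation for $w$ over the time $2\pi/\sqrt{|\sigma|}$, acting on $H^{N+2}\times H^{N+1}$. By Duhamel's formula, $D\Psi(0)$ is a compact perturbation of the unitary flow of $\p_{t'}^2-\p_{x_1'}^2+1$. Its spectrum outside the unit disc is therefore discrete, and we have just seen that it is not empty. We obtain a solution $w\ne0$ which decays exponentially as $t'\to-\infty$, together with its derivatives up to order $N+1$. It is global, since $W'$ is Lipschitz and the problem is one-dimensional.

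There is a point at which $(v,\p v)\notin\Gamma$. Otherwise $v$ would be a function of $\theta$, hence equal to $U(\theta+\alpha)$ for a constant $\alpha$. Then $w$ would be constant or periodic in $t'$, and so would vanish.

Choose $\omega_\e\in\R^{1+d}$ with $\theta(\omega_\e)\in2\pi\mathbb Z$ and $|\omega_\e-(t_0/\e,0)|\le C$. Then
\[
U(\theta/\e)+w\bigl((t,x)/\e-\omega_\e\bigr)
\]
solves \eqref{KG}. Together with its scaled gradient, it lies at a fixed positive distance from $\Gamma$ at a point $(t_\e,x_\e)=(t_0,0)+O(\e)$. Fix $\rho>t_0$ with $|\mathbf v|\rho<t_0$. For $t=0$ and $|x|\le\rho$, the coordinate $t'$ of $(t,x)/\e-\omega_\e$ is at most $-c/\e$. So the perturbation of the Cauchy data is exponentially small in $C^N$ on this ball. We multiply it by a cutoff supported in $\{|x|<\rho\}$ and equal to one near $\{|x|\le t_0\}$. By the finite speed of propagation, this does not change the solution near $(t_\e,x_\e)$.
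\end{proof}

It remains to verify the claims of Remark \ref{rmk}. We refer to \cite{MW} for the facts about Hill's equation. Let $\sigma<0$.

If $U$ is rotational, then $U'>0$, so $0$ is the bottom of the spectrum of $-L$. If (ii) fails, this spectrum is a half-line. By Borg's theorem \cite{Bo}, a periodic potential whose spectrum has no gap is constant. Hence $W''$ is constant, and so is the periodic function $W$.

If $U$ is librational, then $U'$ has two zeros per minimal period, so $0$ is an endpoint of the second gap, which may be closed. If (ii) fails, all the later gaps are closed. For the sine-Gordon equation we have, up to translations, $\sin(U/2)=m\,{\rm sn}(\tau,m)$, where $\tau=Z/\sqrt{|\sigma|}$ and the modulus $m$ lies in $(0,1)$. Thus $-L=-\p_\tau^2+2m^2{\rm sn}^2(\tau,m)-1$. This Lam\'e operator has spectrum $[m^2-1,0]\cup[m^2,\infty)$, and (ii) holds.

\appendix
\section{The proof of Lemma \ref{lem3}}\label{app}

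Let $e_\mu$ be a coordinate vector and $|\zeta|=\delta/M$. Then $d_R(\cdot+\zeta e_\mu)\ge d_{R-\delta}$, and so $\|h(\cdot+\zeta e_\mu)\|_{R-\delta}\le\|h\|_R$. Cauchy's formula in $\zeta$ gives the first inequality of \eqref{nag}.

We have $|\p_jh|\le d_R^{-1/2}\|h\|_R$. Cauchy's estimate on discs of radius $d_R/2$ then gives $|\nabla\p_jh|\le Cd_R^{-3/2}\|h\|_R$. Along the segment from $0$ to $t$, the function $d_R$ decreases at the rate $M$. Integrating on this segment, we obtain
\[
|I\p_jh|\le2M^{-1}R^{1/2}\|h\|_R,\qquad|\nabla I\p_jh|\le CM^{-1}d_R^{-1/2}\|h\|_R,
\]
which is the second inequality of \eqref{nag}.

Finally, $\|h_1h_2\|_R\le\|h_1\|_R\|h_2\|_R$ by Leibniz's rule. The derivatives of $G$ are bounded for $|t|+|{\rm Im}\,x|<R_1$ and $\xi$ in a smaller ball. The chain rule therefore gives $\|D_\xi G(\xi)-D_\xi G(0)\|_R\le C\|\xi\|_R$ for small $\|\xi\|_R$. We deduce \eqref{tay} from
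\[
G(\xi_1)-G(\xi_2)=\int_0^1D_\xi G\bigl(\xi_2+s(\xi_1-\xi_2)\bigr)(\xi_1-\xi_2)\,ds.
\]
This proves the lemma.\qed

\end{document}
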